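\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1.} \em}{\medskip}
\def\eps{\varepsilon}
\def\tO{\tilde{O}}
\DeclareMathOperator{\dec}{dec}

\begin{document}

\title{Radius and Diameter in Sparse Graphs\\ Are as Hard as Branching Program Satisfiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The radius and the diameter of a graph with $n$ nodes and $O(n)$ edges can be computed in
$O(n^2)$ time. For Diameter, this was shown to be essentially optimal under the Strong
Exponential Time Hypothesis, by way of Orthogonal Vectors (OV). For Radius, Abboud,
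Vassilevska Williams and Wang found no reduction from OV, and introduced the Hitting Set
Conjecture to take its place. Now that refutations of the Strong Exponential Time Hypothesis
have been announced, the basis of both lower bounds needs to be reconsidered.

We show that distances in a sparse graph with about $2^{v/2}$ nodes can simulate an arbitrary
small-space computation on all of its $2^v$ inputs. We obtain the following results.
\begin{itemize}
\item An $O(n^{2-\eps})$ time algorithm for either Radius or Diameter, in sparse undirected
unweighted graphs, gives an exponential improvement over exhaustive search for the
satisfiability of branching programs, and hence formulas, of size $2^{o(v)}$.
\item Radius is hard under OV conjectures. It needs time $n^{2k/(k+1)-o(1)}$ under the $k$-OV
Conjecture. This is $n^{4/3-o(1)}$ for ordinary OV, and $n^{2-o(1)}$ if the conjecture holds
for all $k$.
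\item The same reductions rule out ratios below $2$ for Source, Max and Min Radius, and below
$3/2$ for directed Diameter. They also show that the $k$-OV conjectures imply the hypothesis
that detecting directed cycles of fixed length takes almost quadratic time.
\end{itemize}
\end{abstract}

\section{Introduction}

The eccentricity of a node is its distance to the node furthest from it. The smallest
eccentricity in a graph is the radius and the largest is the diameter. Call a graph with $n$
nodes \emph{sparse} if it has $O(n)$ edges, and call a running time \emph{subquadratic} if it
is $O(n^{2-\eps})$ for some $\eps>0$. A breadth-first search from every node finds both
parameters of a sparse unweighted graph in $O(n^2)$ time. Abboud, Vassilevska Williams and
Wang~\cite{AVW16} asked when a subquadratic algorithm exists, and gave a collection of
algorithms and matching conditional lower bounds. Such lower bounds are only as convincing as
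their assumptions, which leads to the question of this paper.

\begin{center}
{\em How weak an assumption suffices to show that Radius and Diameter need quadratic time?}
\end{center}

\paragraph{Barriers.}
The lower bound for Diameter, due to Roditty and Vassilevska Williams~\cite{RV13}, rests on
the case $k=2$ of the following conjecture. In the $k$-OV problem we are given $k$ lists of
$N$ vectors in $\{0,1\}^d$, and must decide whether we can pick one vector from each list so
that their coordinatewise product is zero.

\paragraph{The $k$-OV Conjecture:}
For every $\eps>0$ there is a $c$ such that $k$-OV with $d=c\log N$ cannot be solved in
$O(N^{k-\eps})$ time.

\medskip
Radius resisted this approach. Diameter and OV both ask whether some pair has a property,
whereas Radius asks whether some node is close to all nodes. Because of this mismatch,
\cite{AVW16} based Radius on a new assumption with the right quantifiers. Their \emph{Hitting
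Set (HS) Conjecture} says that it takes essentially quadratic time to decide whether some set
in one list meets all sets in another. Carmosino et al.~\cite{CGI16} then identified an
obstacle to deriving it from OV: both answers to an HS instance have quickly verifiable
certificates, which is not known for OV. Later quadratic lower bounds for Radius assumed the
hardness of minimum weight cycles~\cite{AR18} or minimum weight cliques~\cite{LVW18}.

Much of this foundation gave way in 2026. The main evidence for the $k$-OV conjectures had
been the Strong Exponential Time Hypothesis (SETH)~\cite{Wil05}. OpenAI~\cite{Ope26} and
Anthropic have independently announced subexponential algorithms for CNF formulas of fixed
width, which refute SETH; see~\cite{Fis26} for an account. The weighted clique hypotheses fell
together with the APSP hypothesis~\cite{AV26}, and the hyperclique hypothesis
followed~\cite{Fis26}. As far as we know, the OV and HS conjectures themselves remain open.

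\paragraph{A weaker assumption.}
A \emph{branching program} is a directed acyclic graph with a start node. Each sink is marked
``accept'' or ``reject''. Every other node queries a Boolean variable and has one outgoing
edge for each answer. The size of the program is its number of nodes, and the program is
satisfiable if some assignment leads to an accepting sink.

\paragraph{The Branching Program (BP) Conjecture:}
For all $\eps,\gamma>0$, the satisfiability of branching programs with $v$ variables and size
at most $2^{\gamma v}$ cannot be decided in $O(2^{(1-\eps)v})$ time.

\medskip
Assumptions of this kind were introduced by Abboud, Hansen, Vassilevska Williams and
Williams~\cite{AHVW16} for Edit Distance. To refute the BP Conjecture, one must beat
exhaustive search for every predicate computable in $o(v)$ space. This covers formulas of size
$2^{o(v)}$, including CNFs of unbounded width, and bounded fan-in circuits of depth $o(v)$. By
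the square-root space simulation of Williams~\cite{Wil25}, it also covers all bounded fan-in
circuits of size $v^{1.99}$. The conjecture holds if the $k$-OV Conjecture holds for all $k$,
because a $k$-OV instance is a branching program of size $O(kdN)$ on $k\lceil\log N\rceil$
variables.

Our main result bases both problems on this assumption.

\begin{theorem}\label{thm:main}
The satisfiability of a branching program with $v$ variables and size $S$, where
$2\le S\le 2^v$, reduces deterministically to computing the radius of one sparse undirected
unweighted graph. The number of nodes and the time of the reduction are at most
\[
2^{v/2+O(\sqrt{v\log S})}.
\]
The same holds for the diameter. Hence a subquadratic algorithm for either problem refutes the
BP Conjecture.
\end{theorem}

Thus the quadratic barriers for Radius and Diameter do not depend on SETH, and they need not
fall if OV or HS turns out to be easy. Applying the construction directly to $k$-OV gives an
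explicit exponent for each $k$.

\begin{theorem}\label{thm:ov}
Fix $k\ge2$ and $0<\eps<1/3$. If the radius of a sparse undirected unweighted graph can be
computed in $O(n^{2k/(k+1)-\eps})$ time, then $k$-OV can be solved in $N^{k-\eps}d^{O(1)}$
time.
\end{theorem}

In particular, any subquadratic algorithm for Radius refutes the $k$-OV Conjecture for all
large $k$. To our knowledge this is the first lower bound for Radius from Orthogonal Vectors.
It settles the problem raised in~\cite{AVW16} for the family of $k$-OV conjectures. From the
single conjecture with $k=2$ we obtain the exponent $4/3$, and not $2$.

\subsection{Approximation}

In a directed graph the eccentricity of $c$ can be measured in several ways. Taking the
maximum over $w$ of $d(c,w)$, of $\max\{d(c,w),d(w,c)\}$, or of $\min\{d(c,w),d(w,c)\}$
defines \emph{Source Radius}, \emph{Max Radius} and \emph{Min Radius}, respectively. For these
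problems we recover the inapproximability ratios of~\cite{AVW16} without the HS Conjecture.

\begin{theorem}\label{thm:approx}
Fix $\delta>0$. In sparse directed unweighted graphs, a subquadratic
$(2-\delta)$-approximation for Source Radius, Max Radius or Min Radius refutes the BP
Conjecture. So does a subquadratic $(3/2-\delta)$-approximation for Diameter.
\end{theorem}

For Source Radius, Max Radius and Diameter these ratios match the algorithms in
Table~\ref{tab:results}. Our reductions do not recover the constant-factor gaps for undirected
graphs or for Roundtrip Radius, nor the treewidth lower bounds of~\cite{AVW16}.

\begin{table}[t]\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Problem & Algorithm for sparse graphs & Not subquadratic under BP & Earlier assumption\\
\hline
Undirected Radius & exact, $O(n^2)$ & exact (Thm~\ref{thm:main}) & HS \cite{AVW16}\\
Undirected Diameter & exact, $O(n^2)$ & exact (Thm~\ref{thm:main}) & OV \cite{RV13}\\
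\hline
Source Radius & $2$, $\tO(n^{3/2})$ \cite{AVW16} & $2-\delta$ (Thm~\ref{thm:approx}) & HS \cite{AVW16}\\
Max Radius & $2$, $O(n)$ & $2-\delta$ (Thm~\ref{thm:approx}) & HS \cite{AVW16}\\
Min Radius & $3$, $\tO(n^{3/2})$ \cite{DVV19} & $2-\delta$ (Thm~\ref{thm:approx}) & HS \cite{AVW16}\\
Directed Diameter & $3/2$, $\tO(n^{3/2})$ \cite{RV13,CLR14} & $3/2-\delta$ (Thm~\ref{thm:approx}) & OV \cite{RV13}\\
Directed girth & $2$, subquadratic \cite{DV20} & $2-\delta$ (Thm~\ref{thm:cycle}) & Cycle \cite{DV20}\\
\hline
\end{tabular}
\caption{Lower bounds under the BP Conjecture. All of them also hold if the $k$-OV Conjecture
is true for every $k$.}\label{tab:results}
\end{table}

\subsection{Techniques}

We would like a path in the graph to be a run of the program. The program reads its $v$ input
bits many times, but a node has room for only about $v/2$ bits. A path must therefore forget
half of the input and guess it again at every reading. The difficulty is to make the guesses
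agree.

We encode the input as a \emph{line} in an integer grid. Half of the bits give a starting
point $p$ and the other half give a direction $\theta$. After $t$ readings the path stores
only the point $p+t\theta$. To read again, it guesses the direction, recovers $p$, and moves
one step. It handles a small block of coordinates at a time, which keeps the degrees low. It
also adds up the squared lengths of its steps in a counter, which takes few bits. Among walks
with given endpoints and a given number of steps, the straight walk is the only one that
minimizes this sum. So the two endpoints and the counter certify that all guesses were equal.

No single node knows both endpoints, but a distance is a property of two nodes, and that is
enough. For Diameter, the two nodes are the two ends of the line. For Radius, the path finally
jumps back to a copy of its starting point. The center then chooses half of the satisfying
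assignment and a shortest path chooses the other half. The existential quantifier hidden in
the definition of distance is what overcomes the mismatch described above.

\paragraph{Related work.}
Forcing equality by strict convexity goes back to Behrend~\cite{Beh46}. It underlies graphs
with many unique shortest paths~\cite{Hes03,AB17}, and has been used to enforce consistency in
fine-grained reductions~\cite{ALW14,ABHS19}. The closest relatives of our encoding are
algebraic: Strassen's degeneration of matrix multiplication to a diagonal tensor~\cite{Str87},
and its extension by Vrana and Christandl~\cite{VC17}, in which parties arranged on a cycle
agree on twice as many bits as one edge carries. Layered graphs that replace one coordinate of
a tuple at a time come from the clique-to-cycle reductions of Lincoln, Vassilevska Williams
and Williams~\cite{LVW18}, who also reduce cycle problems to Radius. In their graphs a
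coordinate is guessed once and kept for as long as it is needed. This gives an exponent
approaching $2$ for constraints on pairs, but only $3/2$ for constraints on triples. Our
graphs allow a coordinate to be read repeatedly without being kept.

\subsection{Extensions}

A directed cycle of fixed length $T$ in a graph with $m$ edges can be detected in
$O(m^{2-1/\lceil T/2\rceil})$ time~\cite{AYZ97}. The \emph{Cycle Hypothesis}, usually called
the $k$-Cycle Hypothesis, says that for every $\eps>0$ there is a $T$ for which
$O(m^{2-\eps})$ time is impossible. It has served as a separate assumption in lower bounds for
girth approximation~\cite{DV20} and for dynamic distance problems~\cite{AHR19,PVW20}. We show
that it follows from Orthogonal Vectors.

\begin{theorem}\label{thm:cycle}
If the $k$-OV Conjecture holds for all $k$, then so does the Cycle Hypothesis. Moreover, for
any $\delta>0$, a subquadratic $(2-\delta)$-approximation for the girth of sparse directed
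unweighted graphs refutes the BP Conjecture.
\end{theorem}

Finally, \cite{AVW16} distinguish radius or diameter $2$ from $3$ in sparse graphs in
$n^2/2^{\Omega(\sqrt{\log n})}$ time. A slightly larger saving on general sparse graphs would
resolve a long-standing problem in circuit complexity. This statement involves no conjecture.

\begin{corollary}\label{cor:circuits}
If, for some $\eps>0$, a deterministic algorithm computes the radius, or the diameter, of
sparse undirected unweighted graphs in $O(n^2/2^{(\log n)^{1/2+\eps}})$ time, then
$\mathsf{NEXP}$ is not contained in non-uniform $\mathsf{NC}^1$.
\end{corollary}

\section{Simulating Programs by Paths}\label{sec:sim}

We work on a word RAM, and the conjectures above refer to randomized algorithms. Logarithms
are in base $2$. We write $[M]=\{0,\dots,M-1\}$, and $\|\cdot\|$ is the Euclidean norm.

\paragraph{Block programs.}
The following model covers both branching programs and $k$-OV. A \emph{block program} $\Pi$
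with parameters $(k,N,R,W)$, where $k,R\ge1$ and $N\ge2$, takes an input
$x=(x_1,\dots,x_k)\in[N]^k$. It has a set $Q$ of $W$ states, a start state $q_0$, a set
$F\subseteq Q$ of accepting states, and explicitly given tables
\[
\tau_{t,r}:Q\times[N]\to Q\qquad(1\le t\le R,\ 1\le r\le k).
\]
It runs for $R$ rounds. In round $t$, for $r=1,\dots,k$ in order, it replaces its state $q$ by
$\tau_{t,r}(q,x_r)$. It accepts if its last state is in $F$.

\paragraph{Layered graphs.}
A \emph{layered graph} of depth $T\ge2$ is a directed graph with nonempty layers
$L_0,\dots,L_T$, in which every edge goes from one layer to the next. Its size is its number
of nodes plus its number of edges. We write $A=L_0$ and $B=L_T$, and call $a\in A$
\emph{hitting} if it reaches every node of $B$.

\begin{lemma}\label{lem:sim}
Given a block program $\Pi$ with parameters $(k,N,R,W)$ and an integer $h\ge2$, we can
construct layered graphs $H_\circ$, $H_\exists$ and $H_\forall$ with the following properties.
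\begin{enumerate}
\item[(a)] $H_\circ$ comes with a bijection $a\mapsto a'$ from $A$ to $B$. The program accepts
some input if and only if some $a\in A$ reaches $a'$.
\item[(b)] The program accepts some input if and only if some $a\in A$ is hitting in
$H_\exists$.
\item[(c)] The program accepts every input if and only if every $a\in A$ is hitting in
$H_\forall$.
\end{enumerate}
The first two graphs have depth $(R+1)k+1$ and the third has depth $Rk+1$. Each has size at
most
\begin{equation}\label{eq:size}
W\cdot(R+1)^{O(kh)}\cdot N^{(k+1)/2+1/h},
\end{equation}
where the constant in the exponent is absolute. The construction is deterministic and takes
time near-linear in this bound.
\end{lemma}

\begin{proof}
Let $M=\lceil N^{1/(2h)}\rceil$ and $\ell=kh$. We split a vector $z\in\mathbb Z^\ell$ into
blocks $z[1],\dots,z[k]\in\mathbb Z^h$. Define $\dec:[M]^h\times[M]^h\to[N]$ by reading the
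$2h$ entries as a number in base $M$ and reducing it modulo $N$. This map is onto, since
$M^{2h}\ge N$. For $p,\theta\in[M]^\ell$ let
\[
x(p,\theta)=\bigl(\dec(p[1],\theta[1]),\dots,\dec(p[k],\theta[k])\bigr).
\]
Every input of $\Pi$ has this form. Our nodes will store a \emph{position} in
$Z=[(R+1)M]^\ell$ and a \emph{counter} in $E=\{0,\dots,R\ell M^2\}$. In all the rules below,
an edge is omitted if its head does not belong to the next layer.

\paragraph{The simulation graph.}
All three graphs contain the following graph of depth $Rk+1$. Its first layer is
$A=\{(p,0,q_0):p\in[M]^\ell\}$, and we refer to these nodes simply as $p$. Layers $1$ to $Rk$
are copies of $Z\times E\times Q$. The last layer is a copy $C$ of $Z\times E$.

The edges into layer $(t-1)k+r$ simulate step $r$ of round $t$. Take a node $(z,e,q)$ of the
preceding layer, and any $\eta\in[M]^h$ such that $z[r]-(t-1)\eta\in[M]^h$. Let $z'$ be $z$
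with $\eta$ added to block $r$. We add the edge
\[
(z,e,q)\ \longrightarrow\
\Bigl(z',\ e+\|\eta\|^2,\ \tau_{t,r}\bigl(q,\ \dec(z[r]-(t-1)\eta,\ \eta)\bigr)\Bigr).
\]
A node $(z,e,q)$ of layer $Rk$ has an edge to $(z,e)\in C$ if $q\in F$.

Call a pair consisting of $p\in A$ and $(z,e)\in C$ \emph{tight} if
\[
z=p+R\theta\quad\text{and}\quad e=R\|\theta\|^2\qquad\text{for some }\theta\in[M]^\ell.
\]
This $\theta$ is unique, and we call it the direction of the pair.

\begin{claim}\label{cl:tight}
A tight pair $p,(z,e)$ with direction $\theta$ is joined by a path in the simulation graph if
and only if $\Pi$ accepts $x(p,\theta)$.
\end{claim}

\begin{proof}
Consider a path from $p$ to $(z,e)$. Let $\theta_t\in[M]^\ell$ be the concatenation of the $k$
vectors $\eta$ that it uses in round $t$. Its final position and counter give
$\sum_t\theta_t=R\theta$ and $\sum_t\|\theta_t\|^2=R\|\theta\|^2$. Therefore
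\[
\sum_{t=1}^R\|\theta_t-\theta\|^2
=\sum_{t=1}^R\|\theta_t\|^2-2\Bigl\langle\sum_{t=1}^R\theta_t,\ \theta\Bigr\rangle
+R\|\theta\|^2=0,
\]
and $\theta_t=\theta$ for all $t$. Just before step $r$ of round $t$, block $r$ of the
position is then $p[r]+(t-1)\theta[r]$. So the value passed to $\tau_{t,r}$ is
$\dec(p[r],\theta[r])$. The states along the path are thus the run of $\Pi$ on $x(p,\theta)$,
and the last edge shows that this run accepts.

Conversely, suppose that $\Pi$ accepts $x(p,\theta)$, and choose $\eta=\theta[r]$ in step $r$
of every round. Each choice is allowed, because $z[r]-(t-1)\eta=p[r]$ at that moment. The
coordinates stay between $0$ and $(R+1)(M-1)$, and the counter stays below $R\ell M^2$. The
resulting path follows the accepting run and ends at $(z,e)$.
\end{proof}

Pairs that are not tight may also be joined by paths, and those paths say nothing about $\Pi$.
Each of the three graphs makes such pairs irrelevant.

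\paragraph{The graph $H_\circ$.}
Append $k$ layers after $C$. The first $k-1$ are copies of $Z\times E$, and the last is
$B=\{(p,0):p\in[M]^\ell\}$. We match $p\in A$ with $p'=(p,0)\in B$. The edges into the $r$-th
new layer are as follows. For each $\eta\in[M]^h$, a node $(z,e)$ has an edge to the node
obtained by subtracting $R\eta$ from $z[r]$ and $R\|\eta\|^2$ from $e$.

A path from $(z,e)\in C$ to $p'$ subtracts $R\theta$ and $R\|\theta\|^2$ in total, for some
$\theta\in[M]^\ell$. So the pair $p,(z,e)$ is tight. Conversely, for a tight pair these
subtractions stay inside $Z\times E$ and give a path. By Claim~\ref{cl:tight}, $p$ reaches
$p'$ if and only if $\Pi$ accepts $x(p,\theta)$ for some $\theta$. This proves (a).

\paragraph{The graph $H_\exists$.}
Start from $H_\circ$ and give the nodes of $A$ distinct labels of $\lceil\log|A|\rceil$ bits.
For each bit position $j$ and each $\beta\in\{0,1\}$, add a path with one new node in every
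layer other than $A$ and $B$. Its first node gets an edge from every $a\in A$ whose $j$-th bit
is $\beta$. Its last node gets an edge to $b'$ for every $b\in A$ whose $j$-th bit is
$1-\beta$. The new paths connect $a$ to $b'$ exactly when $a\ne b$. Hence $a$ is hitting if
and only if it reaches $a'$ in $H_\circ$. This proves (b).

\paragraph{The graph $H_\forall$.}
Start from the simulation graph, with $B=C$. We add a \emph{bypass} that connects exactly the
pairs that are not tight. It has its own copy of $Z\times(E\cup\{\bot\})$ in each of the
layers $1,\dots,Rk$, and shares only $A$ and $B$ with the simulation graph. A node $p\in A$
has position $p$ and counter $0$.

For $r=1,\dots,k$, a bypass edge into layer $r$ replaces the block $z[r]$ by an arbitrary
$y\in[(R+1)M]^h$. If the counter is not $\bot$ and $y-z[r]=R\eta$ for some $\eta\in[M]^h$, the
edge adds $R\|\eta\|^2$ to the counter. Otherwise it sets the counter to $\bot$. The bypass
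edges into layers $k+1,\dots,Rk$ change nothing. Finally, a bypass node $(z,f)$ in layer $Rk$
has an edge to $(z,e)\in B$ for every $e\in E$ with $e\ne f$.

For each $p\in A$ and $z\in Z$, exactly one bypass path from $p$ arrives in layer $Rk$ at
position $z$. Its counter is $R\|\theta\|^2$ if $z=p+R\theta$ with $\theta\in[M]^\ell$, and is
$\bot$ otherwise. So the bypass connects $p$ to $(z,e)$ if and only if this pair is not tight.
Together with Claim~\ref{cl:tight}, this proves (c).

\paragraph{Size.}
Since $M\le2N^{1/(2h)}$, we have
\[
|Z|\le(2R+2)^\ell N^{k/2}\qquad\text{and}\qquad |E|\le4R\ell N^{1/h}+1.
\]
Leaving aside the paths added in $H_\exists$, there are $O(Rk)$ layers of $O(W|Z||E|)$ nodes
each. Every out-degree is at most $2((R+1)M)^h+|E|$, which is $(R+1)^{O(\ell)}N^{1/2}$ because
$h\ge2$. The product of these quantities is bounded by~\eqref{eq:size}. The paths added in
$H_\exists$ contribute $O((M^\ell+Rk)\,\ell\log M)$, which is also within this bound. Each
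edge is generated by elementary arithmetic and at most one table lookup.
\end{proof}

We apply the lemma to two kinds of programs.

\begin{lemma}\label{lem:bp}
Let $P$ be a branching program with $v$ variables and size $S$, where $2\le S\le2^v$. In time
$2^{v/2+O(\sqrt{v\log S})}$ we can construct layered graphs $H_\circ,H_\exists,H_\forall$ of
depth $O(S\sqrt v)$ for which the following are equivalent:
\begin{itemize}
\item $P$ is satisfiable;
\item some $a\in A$ reaches $a'$ in $H_\circ$;
\item some $a\in A$ is hitting in $H_\exists$;
\item some $a\in A$ is not hitting in $H_\forall$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k=\lceil\sqrt{v/\log S}\rceil$. Add dummy variables and split the variables into $k$
blocks of $\lceil v/k\rceil$ bits, so that $N=2^{\lceil v/k\rceil}$. The states of the block
program are the nodes of $P$. On reading block $r$, it follows the appropriate edge if the
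current node queries a variable of that block, and otherwise stays where it is. Every round
follows at least one edge until a sink is reached, so we can take $R=W=S$.

Apply Lemma~\ref{lem:sim} with $h=2$. For $H_\circ$ and $H_\exists$ let $F$ be the set of
accepting sinks, and for $H_\forall$ let it be the set of rejecting sinks. The
bound~\eqref{eq:size} becomes
\[
S^{O(k)}N^{k/2+1}=2^{v/2+v/k+O(k\log S)}=2^{v/2+O(\sqrt{v\log S})}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ovprog}
For every integer $s\ge1$, a $k$-OV instance can be written as a block program with parameters
$(k,N,\lceil d/s\rceil,2^s+1)$ that accepts exactly the solutions.
\end{lemma}

\begin{proof}
The input $x_r$ is an index into list $r$. Pad the vectors with zeros and split the
coordinates into chunks of length $s$. Round $t$ checks chunk $t$. A state is either a string
in $\{0,1\}^s$ or an absorbing failure state, and the start state is $1^s$. On reading $x_r$,
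the program multiplies its string coordinatewise by chunk $t$ of the selected vector. As part
of the last step of the round, it resets the state to $1^s$ if the product is zero, and fails
otherwise. It accepts if it has not failed.
\end{proof}

\section{Conditional Lower Bounds}\label{sec:lb}

This section proves Theorems~\ref{thm:main} and~\ref{thm:ov}. The remaining reductions are in
Appendix~\ref{app:lb}. The gadgets adapt those of~\cite{RV13,AVW16} from depth $2$ to
arbitrary depth. We always assume that a layered graph has at least as many nodes as edges.
This can be arranged by adding isolated nodes to $L_1$, which at most doubles the size.

\begin{lemma}\label{lem:undirected}
Given a layered graph $H$ of depth $T$, we can construct in linear time sparse undirected
unweighted graphs $G_{\rm rad}$ and $G_{\rm diam}$ such that:
\begin{itemize}
\item $G_{\rm rad}$ has radius at most $T+1$ if and only if some $a\in A$ is hitting;
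\item $G_{\rm diam}$ has diameter at most $T+2$ if and only if every $a\in A$ is hitting.
\end{itemize}
\end{lemma}

\begin{proof}
Forget the directions in $H$. Add a path $u_0,\dots,u_T$, the \emph{spine}, and join $u_i$ to
every node of $L_i$. We call the nodes of $H$ and of the spine \emph{core} nodes. Attach a new
leaf $b^*$ to each $b\in B$. The two graphs extend this common part as follows.
\begin{itemize}
\item In $G_{\rm rad}$, add a path $y_0,\dots,y_T$ and join $y_0$ to every node of $A$.
\item In $G_{\rm diam}$, attach a new leaf $a^*$ to each $a\in A$.
\end{itemize}

Give level $i$ to $u_i$ and to the nodes of $L_i$, level $T+1$ to each $b^*$, level $-1$ to
each $a^*$, and level $-1-i$ to $y_i$. An edge changes the level by at most one. So a path of
length $T$ from $a\in A$ to $b\in B$ must raise the level at every step. It cannot enter the
spine, since the edges between $H$ and the spine preserve the level. It is therefore a
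directed path of $H$. Thus, in both graphs,
\begin{equation}\label{eq:ab}
d(a,b)=T\ \text{ if $a$ reaches $b$ in $H$},\qquad d(a,b)>T\ \text{ otherwise}.
\end{equation}
Using the spine, any two core nodes are within distance $T+2$. Likewise, each $a\in A$ is
within distance $T+1$ of every core node outside $B$, and each $b\in B$ is within distance
$T+1$ of every core node outside $A$.

\paragraph{Radius.}
Suppose that $a$ is hitting. By~\eqref{eq:ab} and the bounds above, it is within distance
$T+1$ of all core nodes and all leaves $b^*$. Also $d(a,y_i)=i+1\le T+1$. So the radius is at
most $T+1$.

Suppose that no node is hitting. We check that every node $c$ has eccentricity at least $T+2$.
If $c\in A$, then $d(c,b^*)\ge T+2$ for some $b$, by~\eqref{eq:ab}. If $c=y_i$, its level is
at least $T+2$ below that of any $b^*$. Every other $c$ is at distance at least $2$ from
$y_0$, so $d(c,y_T)=d(c,y_0)+T\ge T+2$.

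\paragraph{Diameter.}
Suppose that every $a\in A$ is hitting. Then every node of $A\cup B$ is within distance $T+1$
of every core node, so every leaf is within distance $T+2$ of every core node. Two leaves on
the same side are within distance $4\le T+2$, through $u_0$ or $u_T$. Two leaves on opposite
sides are at distance $T+2$. So the diameter is at most $T+2$. If instead some $a$ does not
reach some $b$, then $d(a^*,b^*)\ge T+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the graphs of Lemma~\ref{lem:bp}. Build $G_{\rm rad}$ from $H_\exists$ and $G_{\rm diam}$
from $H_\forall$. By Lemma~\ref{lem:undirected}, the radius of the first graph and the
diameter of the second each determine whether the program is satisfiable.

An $O(n^{2-\eps})$ time algorithm, with $0<\eps<1$, therefore decides satisfiability in time
\[
2^{(1-\eps/2)v+O(\sqrt{v\log S})}.
\]
If $S\le2^{\gamma v}$ and $\gamma$ is a small enough constant multiple of $\eps^2$, this is
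$O(2^{(1-\eps/4)v})$. This refutes the BP Conjecture.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ov}]
Lemma~\ref{lem:ovprog} with $s=1$ gives a block program with $R=d$ and $W=3$. Apply
Lemma~\ref{lem:sim} with the constant $h=\lceil4/\eps\rceil$, and build $G_{\rm rad}$ from
$H_\exists$. This is a sparse graph with $n\le d^{O(1)}N^{(k+1)/2+1/h}$ nodes whose radius
decides the instance. The assumed algorithm dominates the construction time, since its
exponent exceeds $1$. The exponent of $N$ in the total time is
\[
\Bigl(\frac{k+1}2+\frac1h\Bigr)\Bigl(\frac{2k}{k+1}-\eps\Bigr)
\le k-\frac{3\eps}2+\frac2h\le k-\eps.\qedhere
\]
\end{proof}

\appendix

\section{Missing Reductions}\label{app:lb}

\subsection{Directed Radius and Diameter}

\begin{reminder}{Theorem~\ref{thm:approx}}
In sparse directed unweighted graphs, a subquadratic $(2-\delta)$-approximation for Source
Radius, Max Radius or Min Radius refutes the BP Conjecture. So does a subquadratic
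$(3/2-\delta)$-approximation for Diameter.
\end{reminder}

\begin{proof}
We may assume $\delta<1/2$. Given a layered graph $H$ of depth $T$, let
$K=\lceil2T/\delta\rceil$. Keep the directions in $H$ and add:
\begin{itemize}
\item a \emph{hub} node $o$;
\item for each node $w$ of $H$, an \emph{entry path} of $K$ edges from $o$ to $w$, with new
internal nodes;
\item for each $b\in B$, a path of $K$ edges leaving $b$. Its $K$ new nodes form the
\emph{tail} of $b$, and the last of them is $b^*$.
\end{itemize}
Some nodes, specified below, also get a \emph{return edge} to $o$. Whichever they are, $o$
reaches every node outside the tails within $K$ steps and every tail node within $2K$ steps.
Moreover, $d(o,b^*)=2K$ for all $b\in B$.

The graph is sparse and is $O(K)$ times larger than $H$. For the graphs of Lemma~\ref{lem:bp}
we have $K=O(S\sqrt v)$, so the size remains $2^{v/2+O(\sqrt{v\log S})}$. By the calculation
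in the proof of Theorem~\ref{thm:main}, it suffices to establish the gaps.

\paragraph{Radius.}
Let $H$ consist of two copies of $H_\exists$ that share the layer $A$. The hitting nodes are
unchanged, and no node outside $A$ reaches all of $B$. For Source Radius and Max Radius, give
a return edge to every node other than $o$. For Min Radius, omit the return edges of the tail
nodes.

Suppose that $a$ is hitting. It reaches every tail node within $T+K$ steps through $H$, and
every other node within $1+K$ steps through $o$. When all return edges are present, every node
also reaches $a$ within $1+K$ steps. So each of the three radii is at most $K+T$.

Suppose that no node is hitting. We claim that for every node $c$ there is a $b\in B$ with
$d(c,b^*)\ge2K$. For $c=o$ any $b$ will do. Otherwise, let $w$ be $c$ itself if $c$ lies in
$H$, and else the node of $H$ to which the entry path or tail containing $c$ is attached.
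Choose $b\in B$ that is not reachable from $w$ in $H$. In particular $b\ne w$. Every path from
$c$ to $b^*$ then passes through $o$, and the claim follows.

Hence the Source Radius and the Max Radius are at least $2K$. In the graph for Min Radius,
$b^*$ has no outgoing edge, so $d(b^*,c)=\infty$ and the Min Radius is at least $2K$ as well.
Finally, $2K/(K+T)>2-\delta$.

\paragraph{Diameter.}
Let $H=H_\forall$. Give a return edge to every node except $o$ and the internal nodes of the
entry paths that end in $A$.

Suppose that every $a\in A$ is hitting. The hub, and every node with a return edge, reaches
all nodes within $2K+1$ steps. Any other node reaches some $a\in A$ within $K-1$ steps. From
there it reaches every tail node within $T+K$ further steps, and every other node within $1+K$
further steps. So the diameter is at most $2K+T$.

Suppose that some $a\in A$ does not reach some $b\in B$ in $H$. Let $c$ be the first internal
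node of the entry path of $a$. A path from $c$ to $b^*$ takes $K-1$ steps to reach $a$, at
least one more to reach $o$, and at least $2K$ after that. So the diameter is at least $3K$.
Finally, $3K/(2K+T)>3/2-\delta$.
\end{proof}

\subsection{Cycles and Girth}

\begin{reminder}{Theorem~\ref{thm:cycle}}
If the $k$-OV Conjecture holds for all $k$, then so does the Cycle Hypothesis. Moreover, a
subquadratic $(2-\delta)$-approximation for the girth of sparse directed unweighted graphs
refutes the BP Conjecture.
\end{reminder}

\begin{proof}
Let $H_\circ$ have depth $T$, and identify each $a\in A$ with $a'\in B$. The layers are now
arranged cyclically, so the length of every directed cycle is a multiple of $T$. The cycles of
length exactly $T$ correspond to the paths from a node $a$ to its own copy $a'$. Thus the
girth is $T$ if the program accepts some input, and at least $2T$ otherwise. With
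Lemma~\ref{lem:bp}, this proves the second statement.

For the first statement, suppose that there is an $\eps\in(0,1)$ such that, for every fixed
$T$, directed $T$-cycles can be detected in $O(m^{2-\eps})$ time. Fix $k\ge8/\eps$ and
consider $k$-OV with $d=c\log N$, for any constant $c$. Apply Lemma~\ref{lem:ovprog} with
$s=\lceil\frac12\log N\rceil$. Then $W=O(\sqrt N)$ and $R\le\lceil2c\rceil$.
Lemma~\ref{lem:sim} with $h=2$ gives a graph of size $O(N^{(k+3)/2})$ whose depth $T$ is
bounded in terms of $k$ and $c$. Detecting a $T$-cycle solves the instance, in time with
exponent
\[
\frac{(k+3)(2-\eps)}2\le k+3-\frac{\eps k}2\le k-1.
\]
This exponent does not depend on $c$, so the $k$-OV Conjecture is false.
\end{proof}

\subsection{Circuit Lower Bounds}

\begin{proof}[Proof of Corollary~\ref{cor:circuits}]
We use the following theorem of Williams~\cite{Wil14}; see also~\cite{AHVW16}. Suppose that,
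for every constant $c$, the satisfiability of formulas with $v$ variables and size $v^c$ can
be decided deterministically in $2^v/v^{\omega(1)}$ time. Then $\mathsf{NEXP}$ is not
contained in non-uniform $\mathsf{NC}^1$.

Such a formula can be converted in polynomial time to a branching program of polynomial size.
Theorem~\ref{thm:main} turns the program into a sparse graph with
$n\le2^{v/2+O(\sqrt{v\log v})}$ nodes, in time bounded by the same expression. Also
$n\ge|A|=M^\ell\ge2^{v/2}$. The assumed algorithm therefore takes time
\[
2^{\,v+O(\sqrt{v\log v})-(v/2)^{1/2+\eps}}=2^v/v^{\omega(1)}.\qedhere
\]
\end{proof}

\end{document}
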